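\documentclass[12pt]{amsart}

\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Claim}{Claim}
\newtheorem{Q}{Question}
\newtheorem*{Main}{Main Theorem}

\newcommand{\ZFC}{\ensuremath{\mathsf{ZFC}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\Ult}{\operatorname{Ult}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\res}{\mathbin{\upharpoonright}}

\begin{document}

\title[The $\Omega$ Conjecture]{The $\Omega$ Conjecture and the completeness of Boolean-valued second-order logic}
\author{Claude}
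\date{Autonomous unpublished manuscript}

\begin{abstract}
Ikegami and V\"a\"an\"anen showed that validity is simpler in Boolean-valued second-order logic than in full second-order logic, provided that there is a proper class of Woodin cardinals and Woodin's $\Omega$ Conjecture holds. We prove the $\Omega$ Conjecture: if there is a proper class of Woodin cardinals, then every $\Omega$-valid sentence has a universally Baire proof. The argument allows arbitrary theories and real parameters. From the Woodin cardinals alone, it follows that Boolean-valued second-order logic has a completeness theorem for theories of any size, that its set of validities is $\Delta_2$, and that its L\"owenheim number is smaller than that of full second-order logic.
\end{abstract}

\maketitle

\section{Introduction}

The strength of second-order logic depends on the range of its quantifiers. If they range over a prescribed family of relations, as in Henkin semantics, then the logic has a completeness theorem but cannot characterize the natural numbers. If they range over all relations, then the logic characterizes the structures $V_\alpha$, and the set $0^2$ of its valid sentences is $\Pi_2$-complete in the L\'evy hierarchy~\cite{Vaa}. Ikegami and V\"a\"an\"anen~\cite{IV} proposed to let them range over Boolean-valued relations. A theory has a model in this sense exactly when it has a full model in some set generic extension.

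The aim of~\cite{IV} and of its sequel by Ikegami~\cite{Ikegami} is to show that large cardinals make this logic tamer than full second-order logic. For compactness and Hanf numbers this has been achieved: given a proper class of Woodin cardinals, they are $\omega_1$~\cite{Ikegami} and $\omega$~\cite{Usuba}. For validity, the results depend on an open problem. The set $0^{2b}$ of Boolean-valued validities is Turing equivalent to the set $0^\Omega$ of validities of Woodin's $\Omega$-logic. The upper bounds below $\Pi_2$ discussed in~\cite{IV,Ikegami} assume the \emph{$\Omega$ Conjecture}~\cite{WBook,WCH}, which asserts that $\Omega$-logic is complete. In this paper we prove that conjecture.

\begin{Main}
Suppose there is a proper class of Woodin cardinals. Then for every theory $T$ and every sentence $\phi$ in the language of set theory,
\[
T\vDash_\Omega\phi\quad\Longleftrightarrow\quad T\vdash_\Omega\phi .
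\]
\end{Main}

We obtain it from a version with real parameters (Theorem~\ref{thm:main}). Under the same hypothesis, it has the following consequences.
\begin{itemize}
\item \emph{Completeness.} A second-order sentence follows from a theory in the Boolean-valued semantics if and only if it has a universally Baire proof from a countable part of the theory (Theorem~\ref{thm:complete}).

\item \emph{Validity.} The set $0^{2b}$ is definable over $H_{\delta_0^+}$, where $\delta_0$ is the least Woodin cardinal. So it is $\Delta_2$, and its Turing degree is strictly below that of $0^2$ (Corollary~\ref{cor:validity}).

\item \emph{L\"owenheim numbers.} The L\"owenheim number $\ell^{2b}$ of Boolean-valued second-order logic is less than the L\"owenheim number $\ell^2$ of full second-order logic (Corollary~\ref{cor:low}). This inequality was known to be consistent~\cite{IV}.
\end{itemize}
Table~\ref{table} shows the resulting comparison. The Main Theorem also discharges the $\Omega$ Conjecture as a hypothesis in Woodin's results on the generic multiverse~\cite{WGM}. We do not prove the $\mathsf{AD}^+$ Conjecture, so the definability of $0^{2b}$ in third-order arithmetic remains conditional.

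\begin{table}[h]
\centering
\begin{tabular}{lll}\hline
 & Boolean-valued semantics & Full semantics\\ \hline
Validity & $\Delta_2$ & $\Pi_2$-complete\\
L\"owenheim number & less than $\ell^2$ & $\ell^2$\\
Compactness number & $\omega_1$ & least extendible, if any\\ \hline
\end{tabular}
\medskip
\caption{The two logics under a proper class of Woodin cardinals}\label{table}
\end{table}

Woodin derived the $\Omega$ Conjecture from iterability hypotheses about $V$ (see \cite{WBook,SEM}). He also derived it from the axiom $V=\text{Ultimate-}L$ (see~\cite{WUL}), which according to a recent preprint of Poveda~\cite{Poveda} is incompatible with a supercompact cardinal. We follow the first route. The passage from a universally Baire iteration strategy to completeness, by way of the extender algebra, is Woodin's idea.

What has to be supplied is the iterability. Martin and Steel~\cite{MS} reduced this problem to the uniqueness of cofinal wellfounded branches, their Unique Branch Hypothesis. Woodin~\cite{SEM} and Neeman and Steel~\cite{NS} refuted the general form of that hypothesis, using ultrapowers which are not closed under countable sequences. Steel~\cite{SteelCM} and Sargsyan and Trang~\cite{ST} obtained lower bounds on the strength of its failures. We give a full proof of the case we need, which concerns countable trees whose extenders have inaccessible length and strength.

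Here is the idea. Two wellfounded branches give two models, which we glue along their common part. A composition argument in the style of Feferman and Vaught~\cite{FV} shows that the sets definable in the glued structure are very simple. This yields a comprehension principle, which allows the structure to compare the wellorders of its two sides. The same composition argument then shows that the two sides cannot exchange that much information.

Section~\ref{sec:basics} collects definitions and known results. Section~\ref{sec:branches} treats branches of iteration trees, and Section~\ref{sec:omega} proves the Main Theorem. Section~\ref{sec:sol} gives the applications to second-order logic, and Section~\ref{sec:Q} contains questions.

\section{Basic definitions and theorems}\label{sec:basics}

Our background theory is \ZFC. We take for granted forcing, the elementary theory of extenders and iteration trees~\cite{MS}, and the stationary tower~\cite{Larson}. A \emph{ctm} is a countable transitive model of \ZFC.

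Boolean-valued structures are defined in \cite[Section~2]{Ikegami}. We use the following facts about them.

\begin{Thm}[Ikegami--V\"a\"an\"anen; Ikegami]\label{thm:IV}
Let $T$ be a second-order theory.
\begin{enumerate}[(1)]
\item $T$ has a Boolean-valued model if and only if it has a full model in some set generic extension. A Boolean-valued model yields such a full model with the same first-order universe.
\item Suppose there is a proper class of Woodin cardinals. If every countable subset of $T$ has a Boolean-valued model, then so does $T$. Moreover, $0^{2b}$ and $0^\Omega$ are Turing equivalent.
\end{enumerate}
\end{Thm}

\begin{proof}
See \cite[Sections~2 and~3]{Ikegami} and \cite{IV}.
\end{proof}

\begin{Def}
A set $A\subseteq\omega^\omega$ is \emph{${<}\delta$-universally Baire} if there are trees $U_0,U_1$ with $A=p[U_0]$ whose projections are complementary in every extension by a poset of size less than $\delta$. In such an extension $V[G]$ we write $A_G$ for $p[U_0]$. This does not depend on the choice of trees. The set $A$ is \emph{universally Baire} if it is ${<}\delta$-universally Baire for all $\delta$.

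For a universally Baire set $A$, a ctm $N$ is \emph{$A$-closed} if $A_G\cap N[G]\in N[G]$ whenever $G$ is $V$-generic for a poset in $N$.
\end{Def}

\begin{Def}[Woodin]
Let $T$ be a theory and $\phi$ a sentence in the language of set theory.
\begin{enumerate}[(1)]
\item $T\vDash_\Omega\phi$ if in every set generic extension, every $V_\alpha$ which satisfies $T$ satisfies $\phi$. We put $0^\Omega=\{\phi\mid\emptyset\vDash_\Omega\phi\}$.
\item $T\vdash_\Omega\phi$ if there is a universally Baire set $A$ such that every $A$-closed ctm $N$ with $T\in N$ satisfies ``$T\vDash_\Omega\phi$''.
\end{enumerate}
\end{Def}

Some authors also require in (2) that $L(A,\mathbb R)$ satisfy $\mathsf{AD}^+$ and that all its sets of reals be universally Baire. This is automatic when there is a proper class of Woodin cardinals; see~\cite{BCL}. The $\Omega$ Conjecture is the Main Theorem for $T=\emptyset$.

\begin{Thm}[Woodin's tree production lemma]\label{thm:TPL}
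Let $\delta$ be a Woodin cardinal, $\varphi$ a formula and $a$ a set. Assume the following.
\begin{enumerate}[(1)]
\item If $G$ is generic for a poset of size less than $\delta$, and $H$ is generic over $V[G]$ for a poset of size at most $\delta$, then $V[G]$ and $V[G][H]$ agree on $\varphi(x,a)$ for all reals $x\in V[G]$.
\item If $G$ is generic for the countable stationary tower $\mathbb Q_{<\delta}$, with generic embedding $j\colon V\to M$, then for all reals $x\in V[G]$, we have $V[G]\vDash\varphi(x,a)$ if and only if $M\vDash\varphi(x,j(a))$.
\end{enumerate}
Then there are two trees which project to $\{x\mid\varphi(x,a)\}$ and to its complement in every extension by a poset of size less than $\delta$.
\end{Thm}

\begin{proof}
See \cite[Theorem~4.2]{SteelDM}.
\end{proof}

\begin{Def}
A \emph{nice extender} with critical point $\kappa$ and length $\lambda$ is a map $E\colon X\mapsto j(X)\cap V_\lambda$ on $V_{\kappa+1}$. Here $j\colon V\to M$ is an elementary embedding with critical point $\kappa$, $M$ is transitive, $V_\lambda\subseteq M$, $\kappa<\lambda<j(\kappa)$, and $\lambda$ is inaccessible but not a limit of inaccessible cardinals.
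\end{Def}

The last clause is slightly more restrictive than usual. We identify $E$ with the subset $\{(a,X)\mid a\in E(X)\}$ of $V_\lambda$. For inaccessible $\lambda$, the structure $(V_\lambda,\in,E)$ decides whether $E$ is a nice extender of length $\lambda$, since countable completeness mentions only elements of $V_\lambda$. If $i_E$ is the ultrapower embedding, then $i_E(\lambda)$ is the length of a prewellorder uniformly definable over this structure.

Let $E$ be a nice extender of a transitive model $M$, and let $P$ be a transitive model with the same $V_{\kappa+1}$ as $M$. The elements of $\Ult(P,E)$ are the classes $[a,f]=i_E(f)(a)$, where $a\in V^M_\lambda$ and $f\in P$ has domain $V_\kappa^P$. \L o\'s's theorem says that $[a_1,f_1],\dots,[a_n,f_n]$ satisfy $\varphi$ if and only if
\begin{equation}\label{eq:los}
(a_1,\dots,a_n)\in E\bigl(\{(u_1,\dots,u_n)\in V^P_\kappa\mid P\vDash\varphi[f_1(u_1),\dots,f_n(u_n)]\}\bigr).
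\end{equation}
The models $\Ult(P,E)$ and $\Ult(M,E)$ have the same $V_{i_E(\kappa)+1}$.

\begin{Def}
An \emph{iteration tree} $\T$ of length $\mu$ on a transitive model $M_0$ of \ZFC{} consists of a tree order $<_\T$ on $\mu$, transitive models $M_\xi$ for $\xi<\mu$, commuting embeddings $i_{\eta\xi}$ for $\eta<_\T\xi$, and extenders $E_\xi$ for $\xi+1<\mu$, such that:
\begin{enumerate}[(1)]
\item $E_\xi$ is a nice extender of $M_\xi$, with critical point $\kappa_\xi$ and length $\lambda_\xi$, and the $\lambda_\xi$ are strictly increasing;
\item the immediate $<_\T$-predecessor $\xi^*$ of $\xi+1$ is the least $\eta$ with $\kappa_\xi<\lambda_\eta$, and $i_{\xi^*,\xi+1}$ is the ultrapower embedding into $M_{\xi+1}=\Ult(M_{\xi^*},E_\xi)$;
\item for limit $\xi$, the $<_\T$-predecessors of $\xi$ are cofinal in $\xi$, and $M_\xi$ is the direct limit along them.
\end{enumerate}
In a \emph{putative} tree, the last model, if there is one, may be illfounded. A branch is \emph{maximal} if it has limit order type and is not the set of predecessors of a node. For a branch $b$ of limit order type, $M_b$ is the direct limit along $b$, with embeddings $i_{\eta b}$. If $b$ is cofinal, then $\T^\frown b$ is the putative tree extending $\T$ with last model $M_b$.
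\end{Def}

Put $\nu_\xi=\sup(\{\omega\}\cup\{\lambda_\eta\mid\eta<\xi\})$. The following standard facts are proved by induction along the tree.
\begin{enumerate}[(T1)]
\item For $\eta<\xi$, the models $M_\eta$ and $M_\xi$ have the same $V_{\lambda_\eta}$, and $\lambda_\eta$ is inaccessible in $M_\xi$.
\item The embedding $i_{\eta\xi}$ is the identity on $V^{M_\eta}_{\nu_\eta}$.
\item Every element of $M_\xi$ has the form $i_{0\xi}(f)(a)$ with $f\in M_0$ and $a\in V^{M_\xi}_{\nu_\xi}$.
\end{enumerate}
Since $\lambda_\xi$ is not a limit of inaccessibles in $M_\xi$, (T1) gives $\nu_\xi<\lambda_\xi$.

Given an elementary $\pi\colon M_0\to M_0'$, the copying construction of~\cite{MS} produces a tree $\pi\T$ on $M'_0$ with the same tree order. It can be continued as long as its models are wellfounded. Each model and each branch model of $\T$ embeds into the corresponding model of $\pi\T$, and $(\sigma\circ\pi)\T=\sigma(\pi\T)$.

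\begin{Thm}[Martin--Steel]\label{thm:MS}
Let $\theta$ be inaccessible, $P$ a ctm, and $\pi\colon P\to V_\theta$ elementary. Let $\T$ be a countable putative tree on $P$ such that for each $\eta$, the critical points $\kappa_\xi$ which are less than $\lambda_\eta$ are bounded in $\lambda_\eta$. Then at least one of the following holds:
\begin{enumerate}[(1)]
\item there are a maximal branch $e$ and an elementary $\sigma\colon M_e\to V_\theta$ with $\sigma\circ i_{0e}=\pi$;
\item $\T$ has a last model, and that model embeds elementarily into $V_\theta$.
\end{enumerate}
\end{Thm}

\begin{proof}
The boundedness assumption makes $\T$ a plus two tree, so \cite[Theorem~3.12]{MS} applies.
\end{proof}

Finally we recall the extender algebra. For an ordinal $\gamma$, a \emph{$\gamma$-formula} is built from propositional variables $v_\xi$ ($\xi<\gamma$) by negations and set-sized disjunctions. A set $X\subseteq\gamma$ is regarded as a truth assignment. Let $E$ be a nice extender of some transitive model, with critical point above $\gamma$. We say that $X$ \emph{violates} $E$ if there is a set $\Phi\in\dom(E)$ of $\gamma$-formulas such that $X$ satisfies some member of $E(\Phi)$ but no member of $\Phi$.

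\begin{Thm}[Woodin]\label{thm:EA}
Let $Q$ be a transitive model of \ZFC{} in which $\delta$ is Woodin, and let $\gamma\le\nu<\delta$. Suppose that $X\subseteq\gamma$ violates no nice extender of $Q$ which lies in $V_\delta^Q$ and has critical point above $\nu$. Then $X$ belongs to a set generic extension $Q[X]$ of $Q$.
\end{Thm}

\begin{proof}
We recall the argument from \cite{Farah,SteelOut}. In $Q$, take as axioms the formulas $\psi\to\bigvee\Phi$, where $E$ is an extender as in the statement, $\Phi\in\dom(E)$ is a set of $\gamma$-formulas, and $\psi\in E(\Phi)$. Let $\mathbb B$ be the algebra of $\gamma$-formulas in $V_\delta$, modulo provability from these axioms in infinitary propositional logic.

Suppose that $\Psi\subseteq V_\delta$ represents an antichain of size $\delta$. By Woodinness, there is such an $E$, with critical point $\kappa$, for which $E(\Psi\cap V_\kappa)$ contains some $\psi\in\Psi\setminus V_\kappa$. Then $\psi\to\bigvee(\Psi\cap V_\kappa)$ is an axiom, which is absurd. So every maximal antichain in $Q$ has size less than $\delta$, and its disjunction is provable. As $X$ satisfies the axioms, the formulas true of $X$ form a $Q$-generic filter on $\mathbb B$.
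\end{proof}

\section{Branches of countable iteration trees}\label{sec:branches}

In this section we prove the iterability needed for the Main Theorem. The inaccessible cardinals in the statement serve only to replace proper classes by sets.

\begin{Thm}\label{thm:branch}
Suppose there is a proper class of inaccessible cardinals, and let $\T$ be a countable iteration tree on $V$.
\begin{enumerate}[(1)]
\item If $\T$ has limit length, then it has exactly one cofinal wellfounded branch.
\item If $\T$ has a last model, then every putative tree which extends $\T$ by one extender has a wellfounded last model.
\end{enumerate}
\end{Thm}

The models of $\T$ need not be closed under countable sequences, but they have a covering property. Countability always refers to $V$.

\begin{Lem}\label{lem:cover}
Let $M_\xi$ be a model of a countable iteration tree on $V$, and let $Y\subseteq M_\xi$ be countable.
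\begin{enumerate}[(1)]
\item There is a function $g\in M_\xi$ with domain $V^{M_\xi}_{\nu_\xi}$ and $Y\subseteq\ran(g)$. Hence every regular cardinal of $M_\xi$ above $|V_{\nu_\xi}|^{M_\xi}$ has uncountable cofinality in $V$. In particular, this holds for $\lambda_\xi$.
\item If $\xi=\zeta+1$, then there is such a function $g\in M_\xi$ with domain $V^{M_\xi}_{\nu_\zeta}$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1), use (T3) to list $Y$ as $i_{0\xi}(f_n)(a_n)$ for $n<\omega$. The sequence $\vec f=(f_n\mid n<\omega)$ belongs to $M_0=V$. Put $g(n,a)=i_{0\xi}(\vec f)(n)(a)$ where this is defined, and let $g$ take the value $\emptyset$ elsewhere.

For (2), part (1) gives $g_1\in M_\xi$ and a countable $Y_1\subseteq V^{M_\xi}_{\lambda_\zeta}=V^{M_\zeta}_{\lambda_\zeta}$ with $Y\subseteq g_1[Y_1]$. Applied to $M_\zeta$, it gives a function $g_0\colon V^{M_\zeta}_{\nu_\zeta}\to V^{M_\zeta}_{\lambda_\zeta}$ in $M_\zeta$ whose range includes $Y_1$. Since $\lambda_\zeta>\nu_\zeta$ is inaccessible in $M_\zeta$, we have $g_0\in V^{M_\zeta}_{\lambda_\zeta}\subseteq M_\xi$. Take $g=g_1\circ g_0$.
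\end{proof}

We first deal with uniqueness. Until the end of Lemma~\ref{lem:unique}, fix an iteration tree $\T$ on $V$ of countable limit length $\mu$, and cofinal wellfounded branches $b$ and $c$. Put
\[
\delta=\sup_{\xi<\mu}\lambda_\xi,\qquad W=\bigcup_{\xi<\mu}V_{\lambda_\xi}^{M_\xi}=V_\delta^{M_b}=V_\delta^{M_c},\qquad W_\gamma=W\cap V_\gamma .
\]
By symmetry we may assume that $(\delta^+)^{M_b}\le(\delta^+)^{M_c}$. Put $\epsilon=(\delta^+)^{M_b}$.

An \emph{index} is an ordinal below $\mu$ or one of the symbols $b,c$. We treat $b$ and $c$ as two limit indices above all $\xi<\mu$, with $\xi<_\T b$ meaning $\xi\in b$, and likewise for $c$. We put $\lambda_b=\lambda_c=\delta$. Fix an inaccessible $\theta>\delta$. All the embeddings of the tree fix $\theta$, so the sets $N_\eta=V_\theta^{M_\eta}$ arise from $V_\theta$ by the same ultrapowers and direct limits.

\begin{Def}
For $\xi\le\mu$, the structure $\NN_\xi$ is the disjoint union of copies of $(N_\eta,\in)$, where $\eta$ ranges over $[\xi,\mu)\cup\{b,c\}$. We call the copy of $N_\eta$ the \emph{sort} $\eta$. The structure has the following further relations:
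\begin{enumerate}[(1)]
\item a unary predicate for each sort;
\item the graph of $i_{\eta\eta'}$, for any two of its sorts with $\eta<_\T\eta'$;
\item the relation $\approx$, which holds between $x$ of sort $\eta$ and $y$ of a different sort $\eta'$ when $x$ and $y$ are the same set and this set has rank less than $\min(\lambda_\eta,\lambda_{\eta'})$.
\end{enumerate}
\end{Def}

So $\NN_\mu$ consists of $N_b$ and $N_c$ glued along $W$. Equality between large ordinals of different sorts is not one of the given relations.

By a \emph{formula} over these structures we mean a formula of $\mathcal L_{\infty\omega_1}$ with countably many free variables and finite quantifier rank. Thus arbitrary set-sized conjunctions and disjunctions are allowed, and a block of countably many like quantifiers adds one to the rank. \emph{Definable} means definable by such a formula with countably many parameters. If $\eta<\xi$, then whatever is definable in $\NN_\xi$ is definable in $\NN_\eta$, by restricting the quantifiers to the appropriate sorts.

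The following lemma is the composition argument. It says that the behaviour in $\NN_\xi$ of an element of $N_\xi$ is determined by a small amount of information, which can be computed in $M_\xi$.

\begin{Lem}\label{lem:types}
Let $\xi=\zeta+1<\mu$, let $d<\omega$, and let $p$ be a countable subset of $\NN_\xi$. If $\xi\notin c$, let $K$ be the subset $\bigcup_{\eta\in c\cap\xi}i_{\eta c}[N_\eta]$ of the sort $c$. Otherwise let $K=\emptyset$.

Then there are $\gamma<\lambda_\zeta$ and a function $t\colon N_\xi\to W_\gamma$ in $M_\xi$ such that whenever $t(y)=t(y')$, the elements $y$ and $y'$ satisfy in $\NN_\xi$ the same formulas of rank at most $d$ with parameters from $p\cup K$.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:cover}, $\lambda_\zeta$ has uncountable cofinality. So we can fix a limit ordinal $\rho<\lambda_\zeta$ which is above $\nu_\zeta$ and above every $\kappa_\eta$ that is less than $\lambda_\zeta$. Consequently, an extender of $\T$ which is applied to a model before $M_\xi$ has its domain included in $W_\rho$.

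To each index $\eta$ and each $x\in N_\eta$ we assign a finite \emph{support} $s_\eta(x)\subseteq N_\xi$ by recursion.
\begin{itemize}
\item If $\eta<\xi$, then $s_\eta(x)=\emptyset$. Also $s_\xi(x)=\{x\}$.
\item If $\eta\ge\xi$ and $x\in N_{\eta+1}$, choose a representation $x=[a,f]$, and let $s_{\eta+1}(x)=s_\eta(a)\cup s_{\eta^*}(f)$.
\item If $\eta>\xi$ is a limit index, choose $\eta'$ and $x'$ with $\xi\le\eta'<_\T\eta$ and $x=i_{\eta'\eta}(x')$, and let $s_\eta(x)=s_{\eta'}(x')$.
\end{itemize}
Let $s$ be the union of the supports of the members of $p$ and of the sets $s_\eta(E_\eta)$ for $\xi\le\eta<\mu$. Then $s$ is countable. Call $\pi$ \emph{admissible} if it is an isomorphism between two elementary substructures of $N_\xi$ which include $W_\rho\cup s$, and it fixes $W_\rho\cup s$ pointwise.

\begin{Claim}\label{cl:extend}
Every admissible $\pi$ extends to a partial isomorphism $\hat\pi$ of $\NN_\xi$ which fixes $p\cup K$ pointwise and is defined at every element whose support is included in $\dom(\pi)$. The operation $\pi\mapsto\hat\pi$ respects inclusions and inverses.
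\end{Claim}

\begin{proof}[Proof of Claim~\ref{cl:extend}]
Let $\pi_\eta$ be the identity on $N_\eta$ for $\eta<\xi$, and let $\pi_\xi=\pi$. Above $\xi$, define partial maps at successor and limit indices by
\begin{align*}
\pi_{\eta+1}([a,f])&=[\pi_\eta(a),\pi_{\eta^*}(f)] &&\text{for $a\in\dom(\pi_\eta)$ and $f\in\dom(\pi_{\eta^*})$},\\
\pi_\eta(i_{\eta'\eta}(x))&=i_{\eta'\eta}(\pi_{\eta'}(x)) &&\text{for $\xi\le\eta'<_\T\eta$ and $x\in\dom(\pi_{\eta'})$}.
\end{align*}
We show by induction on $\eta\ge\xi$ that $\pi_\eta$ is well defined and that the following hold.
\begin{enumerate}[(i)]
\item $\pi_\eta$ is an isomorphism between elementary substructures of $N_\eta$. It is defined at $x$ if $s_\eta(x)\subseteq\dom(\pi)$, and it fixes $x$ if $s_\eta(x)\subseteq s$.
\item If $\xi\le\eta'<\eta$, then $\pi_\eta\res W_{\lambda_{\eta'}}=\pi_{\eta'}\res W_{\lambda_{\eta'}}$ as partial functions.
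\item If $\eta'<_\T\eta$, and either $\eta'\ge\xi$ or $\xi\not\le_\T\eta$, then $\pi_\eta\circ i_{\eta'\eta}=i_{\eta'\eta}\circ\pi_{\eta'}$ on $\dom(\pi_{\eta'})$.
\end{enumerate}
For $\eta=\xi$ there is nothing to prove.

Consider the step from $\eta$ to $\eta+1$, and write $E=E_\eta$ and $\kappa=\kappa_\eta$. By (i), $\pi_\eta$ fixes $E$, and hence $\kappa$ and $\lambda_\eta$. We have
\begin{equation}\label{eq:agree}
\pi_{\eta^*}\res W_{\kappa+1}=\pi_\eta\res W_{\kappa+1}.
\end{equation}
If $\eta^*\ge\xi$, this follows from (ii). If $\eta^*<\xi$, then $W_{\kappa+1}\subseteq W_\rho$, and both sides are the identity on all of $W_{\kappa+1}$, by (ii) and admissibility.

Take $f_1,\dots,f_n\in\dom(\pi_{\eta^*})$ and a first-order formula $\varphi$, and let $Y$ be the set to which $E$ is applied in~\eqref{eq:los}. Then $Y\in\dom(\pi_{\eta^*})$, and $\pi_{\eta^*}(Y)$ is the corresponding set for the functions $\pi_{\eta^*}(f_k)$. By~\eqref{eq:agree}, for $\vec a\in\dom(\pi_\eta)$,
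\[
\vec a\in E(Y)\iff\pi_\eta(\vec a)\in E(\pi_\eta(Y))\iff\pi_\eta(\vec a)\in E(\pi_{\eta^*}(Y)).
\]
So $\pi_{\eta+1}$ is well defined and preserves first-order truth in $N_{\eta+1}$. Its domain is an elementary substructure by the Tarski--Vaught test, because a function on $W_\kappa$ choosing witnesses can be found in $\dom(\pi_{\eta^*})$. The same applies to its range. The assertions about supports follow from the definition of $s_{\eta+1}$. This gives (i).

Since $a=[a,\mathrm{id}]$, the map $\pi_{\eta+1}$ extends $\pi_\eta\res W_{\lambda_\eta}$. Conversely, suppose that $y=[a,f]\in W_{\lambda_\eta}$, with $a\in\dom(\pi_\eta)$ and $f\in\dom(\pi_{\eta^*})$. The function $f'=f\cap W_\kappa$ lies in $\dom(\pi_\eta)$ by~\eqref{eq:agree}, and $y=E(f')(a)$. Hence $y\in\dom(\pi_\eta)$. This gives (ii) for $\eta'=\eta$, and so for all $\eta'$. Constant functions give (iii) for $\eta'=\eta^*$. The other instances of (iii) follow from the induction hypothesis if $\eta^*\ge\xi$, and from the fact that the maps before $\xi$ are identities if $\eta^*<\xi$.

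Let $\eta$ be a limit index. By (iii) at earlier stages, $\pi_\eta$ is well defined, and (i) and (iii) pass to the direct limit. For (ii), fix $\eta'$. If $\eta'<\eta''<_\T\eta$, then $i_{\eta''\eta}$ is the identity on $W_{\lambda_{\eta'}}$ by (T2). So $\pi_\eta\res W_{\lambda_{\eta'}}$ is the union of the maps $\pi_{\eta''}\res W_{\lambda_{\eta'}}$, each of which equals $\pi_{\eta'}\res W_{\lambda_{\eta'}}$.

Let $\hat\pi$ act as $\pi_\eta$ on each sort $\eta$ of $\NN_\xi$. The defining formulas show that $\pi\mapsto\hat\pi$ respects inclusions and inverses. By (i), (ii) and (iii) respectively, $\hat\pi$ and its inverse preserve $\in$, $\approx$ and the graphs of the embeddings. Finally, $\hat\pi$ fixes $p$ pointwise by (i), and $K$ pointwise by (iii).
\end{proof}

We now work in $M_\xi$, where we fix a wellorder $\lhd$ of $N_\xi$. For a finite tuple $\vec z$ from $N_\xi$, let $H(\vec z)$ be the set of elements first-order definable in $(N_\xi,\in,\lhd)$ from $\vec z$ and members of $W_\rho$. This is an elementary substructure of $N_\xi$. With $\varphi$ ranging over first-order formulas, put
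\begin{align*}
\tp_0(\vec z)&=\{(\varphi,a)\mid a\in W_\rho\text{ and }(N_\xi,\in,\lhd)\vDash\varphi[\vec z,a]\},\\
\tp_{n+1}(\vec z)&=\bigl(\tp_n(\vec z),\ \{\tp_n(\vec z,w)\mid w\in N_\xi\}\bigr).
\end{align*}
Each function $\tp_n$ belongs to $M_\xi$ and takes values in $W_\gamma$, where $\gamma=\rho+\omega<\lambda_\zeta$.

Return to $V$. By Lemma~\ref{lem:cover}(2), every countable subset of $N_\xi$ is included in $H(w)$ for a single $w\in N_\xi$. Fix $g\in N_\xi$ with $s\subseteq H(g)$. If $\tp_0(g,\vec z)=\tp_0(g,\vec z\,')$, then evaluating the same definitions at the two tuples gives an admissible map
\[
\pi_{\vec z,\vec z\,'}\colon H(g,\vec z)\to H(g,\vec z\,')
\]
which sends $\vec z$ to $\vec z\,'$.

\begin{Claim}\label{cl:bf}
If $\tp_n(g,\vec z)=\tp_n(g,\vec z\,')$, then $\hat\pi_{\vec z,\vec z\,'}$ preserves the truth in $\NN_\xi$ of all formulas of rank at most $n$.
\end{Claim}

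\begin{proof}[Proof of Claim~\ref{cl:bf}]
We use induction on $n$. Atomic formulas are preserved by Claim~\ref{cl:extend}, and the connectives cause no difficulty. Suppose the types agree at level $n+1$, and $\exists\vec v\,\varphi(\vec v,\vec x)$ holds, where $\varphi$ has rank at most $n$ and $\vec x$ comes from the domain of $\hat\pi_{\vec z,\vec z\,'}$. Choose witnesses $\vec v$. Their supports form a countable set, which is included in some $H(w)$. There is $w'$ with $\tp_n(g,\vec z,w)=\tp_n(g,\vec z\,',w')$. The map $\hat\pi_{\vec zw,\vec z\,'w'}$ extends $\hat\pi_{\vec z,\vec z\,'}$, is defined on $\vec v$, and preserves $\varphi$ by the induction hypothesis. So the existential formula holds of the image of $\vec x$. The converse is symmetric.
\end{proof}

The function $t(y)=\tp_d(g,y)$ is as required, since $\hat\pi_{y,y'}$ sends $y$ to $y'$ and fixes $p\cup K$ pointwise. This proves Lemma~\ref{lem:types}.
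\end{proof}

We say that a subset $Z$ of a set $D$ is \emph{determined by} a family $\mathcal A$ if any two elements of $D$ which belong to the same members of $\mathcal A$ are both in $Z$ or both outside $Z$. For countable $\mathcal A$, this is an analogue of Henson's countably determined sets in nonstandard analysis~\cite{Henson}. In the next lemma, the family $\mathcal A$ is included in the model but need not be an element of it.

\begin{Lem}\label{lem:det}
${}$
\begin{enumerate}[(1)]
\item Let $\xi<\mu$. Every subset of $N_\xi$ which is definable in $\NN_\xi$ is determined by a countable family $\mathcal A\subseteq M_\xi$.
\item Every subset of $W$ which is definable in $\NN_\mu$, as a subset of the sort $b$, is determined by a countable family $\mathcal A\subseteq W$.
\end{enumerate}
\end{Lem}

\begin{proof}
We prove (1) by induction on $\xi$. Let $Z\subseteq N_\xi$ be definable in $\NN_\xi$. If $\xi=0$, then $Z\in V=M_0$, and we take $\mathcal A=\{Z\}$.

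Let $\xi$ be a limit. For each $\eta<_\T\xi$, the set $i_{\eta\xi}^{-1}[Z]$ is definable in $\NN_\eta$, so it is determined by a countable $\mathcal A_\eta\subseteq M_\eta$. Any two elements of $N_\xi$ lie in the range of a single $i_{\eta\xi}$. Hence $Z$ is determined by
\[
\mathcal A=\{i_{\eta\xi}(B)\mid\eta<_\T\xi\text{ and }B\in\mathcal A_\eta\}.
\]

Let $\xi=\zeta+1$. Apply Lemma~\ref{lem:types} to the rank and the parameters of a definition of $Z$. We obtain $\gamma<\lambda_\zeta$ and $t\colon N_\xi\to W_\gamma$ in $M_\xi$ such that $Z=t^{-1}[Z']$, where $Z'=t[Z]$. In $M_\xi$, choose $u\colon\ran(t)\to N_\xi$ such that $t\circ u$ is the identity. Then $u\in N_\xi$ and $Z'=u^{-1}[Z]$. Using the parameter $u$ and the relation $\approx$, we can therefore define $Z'$ in $\NN_\zeta$ as a subset of the sort $\zeta$. By the induction hypothesis, $Z'$ is determined by a countable $\mathcal A'\subseteq M_\zeta$. For $B\in\mathcal A'$ we have $B\cap W_\gamma\in V^{M_\zeta}_{\lambda_\zeta}\subseteq M_\xi$. So the sets $t^{-1}[B\cap W_\gamma]$ belong to $M_\xi$, and they determine $Z$.

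For (2), let $Z\subseteq W$ be definable in $\NN_\mu$. For each $\xi<\mu$, the relation $\approx$ allows us to define $Z\cap W_{\lambda_\xi}$ in $\NN_{\xi+1}$ as a subset of the sort $\xi+1$. By (1), this set is determined by a countable $\mathcal A_\xi\subseteq M_{\xi+1}$. The sets $B\cap W_{\lambda_\xi}$, for $\xi<\mu$ and $B\in\mathcal A_\xi$, belong to $W$ because $\lambda_\xi<\lambda_{\xi+1}$. Together they determine $Z$.
\end{proof}

Lemma~\ref{lem:det}(2) is a comprehension principle, because our formulas can quantify over the sets determined by countable subfamilies of $W$. As in second-order arithmetic, comprehension makes wellorders comparable.

\begin{Lem}\label{lem:compare}
The relation $I=\{(\alpha,\alpha)\mid\alpha<\epsilon\}$, between the sorts $b$ and $c$, is definable in $\NN_\mu$.
\end{Lem}

\begin{proof}
For ordinals $\alpha$ of sort $b$ and $\beta$ of sort $c$, let $J(\alpha,\beta)$ say that there are
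\begin{itemize}
\item surjections $f\colon\delta\to\alpha+1$ in $N_b$ and $g\colon\delta\to\beta+1$ in $N_c$, and
\item a set $Z\subseteq W$ determined by a countable subfamily of $W$,
\end{itemize}
such that $\{(f(x),g(y))\mid x,y<\delta\text{ and }(x,y)\in Z\}$ is an order isomorphism from $\alpha$ onto $\beta$.

The sets $Z$ in question are exactly those of the form
\[
\bigl\{w\in W\bigm|\{n\mid w\in B_n\}\in D\bigr\},\qquad\text{where $B_0,B_1,\ldots\in W$ and $D\subseteq\wp(\omega)$}.
\]
For fixed $D$, membership in this set is a quantifier-free condition on $w$ and the $B_n$. So $J$ is expressed by one block of quantifiers over $f,g,B_0,B_1,\dots$, followed by a disjunction over all $D$ of formulas of one fixed finite rank. Here $\approx$ is used to identify the two copies of $\delta$. Thus $J$ is definable in $\NN_\mu$.

Since both models are transitive, $J(\alpha,\beta)$ implies $\alpha=\beta<\epsilon$. We show by induction that $J(\alpha,\alpha)$ holds for all $\alpha<\epsilon$. Choose surjections $f\in N_b$ and $g\in N_c$ from $\delta$ onto $\alpha+1$, and let
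\[
Z=\{(x,y)\in\delta\times\delta\mid f(x)<\alpha\text{ and }J(f(x),g(y))\}.
\]
This set is definable in $\NN_\mu$. By Lemma~\ref{lem:det}(2), it is determined by a countable subfamily of $W$. By the induction hypothesis, the relation which it induces through $f$ and $g$ is the identity on $\alpha$. So $f$, $g$ and $Z$ witness $J(\alpha,\alpha)$. Hence $J=I$.
\end{proof}

\begin{Lem}\label{lem:unique}
The branches $b$ and $c$ are equal.
\end{Lem}

\begin{proof}
Suppose not. Then $b\cap c$ is bounded in $\mu$.

In $M_b$, the ordinal $\delta$ is a limit of inaccessibles, so $W$ has size $\delta$ there. By Lemma~\ref{lem:cover}(1) for $\T^\frown b$, the ordinal $\epsilon$ has uncountable cofinality in $V$. Since $N_c$ is the union of the countably many sets $i_{\eta c}[N_\eta]$, there is $\eta_0\in c$ such that
\[
C=\epsilon\cap i_{\eta_0c}[N_{\eta_0}]
\]
is unbounded in $\epsilon$.

Choose a successor $\xi=\zeta+1\in b\setminus c$ above $\eta_0$, so large that $\delta=i_{\xi b}(\bar\delta)$ for some $\bar\delta$. By (T2), $\bar\delta\ge\lambda_\zeta$. Let $\bar\epsilon=(\bar\delta^+)^{M_\xi}$, so that $i_{\xi b}(\bar\epsilon)=\epsilon$. Each ultrapower embedding along $b$ is continuous at every regular cardinal of its domain other than its critical point, and so at every successor cardinal. Continuity passes to direct limits. Therefore $i_{\xi b}[\bar\epsilon]$ is cofinal in $\epsilon$.

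For $\beta\in C$, let $y_\beta<\bar\epsilon$ be the least ordinal $y$ with $i_{\xi b}(y)>\beta$. Regard $\beta$ as an element of the sort $c$. Then $y_\beta$ is the unique solution in $\NN_\xi$ of the condition
\begin{quote}
$y$ is the least ordinal of sort $\xi$ such that $I(\alpha,\beta)$ holds for some $\alpha\in i_{\xi b}(y)$.
\end{quote}
By Lemma~\ref{lem:compare}, this is expressed by a single formula, of some rank $d$, in $y$, $\beta$ and a countable set $p$ of parameters which does not depend on $\beta$.

Apply Lemma~\ref{lem:types} to $\xi$, $d$ and $p$ to obtain $t\colon N_\xi\to W_\gamma$. Since $\xi\notin c$ and $\eta_0\in c\cap\xi$, we have $C\subseteq K$. So for each $\beta\in C$, no element other than $y_\beta$ has the value $t(y_\beta)$. Thus every $y_\beta$ belongs to
\[
Y=\bigl\{y<\bar\epsilon\bigm| t^{-1}[\{t(y)\}]=\{y\}\bigr\}.
\]
The set $Y$ belongs to $M_\xi$, where its size is at most $|W_\gamma|<\lambda_\zeta\le\bar\delta$. So $Y$ is bounded by some $y^*<\bar\epsilon$. Then $C\subseteq i_{\xi b}(y^*)<\epsilon$, contradicting the choice of $C$.
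\end{proof}

Existence now follows from Theorem~\ref{thm:MS}. That uniqueness yields existence is an idea of Martin and Steel~\cite{MS}; we give the details for our trees.

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
Uniqueness is Lemma~\ref{lem:unique}. Suppose that existence in (1) fails, or that (2) fails. In the second case, let $\T$ denote the extended putative tree. A maximal branch of $\T$ which is not cofinal is a cofinal branch of some initial segment of $\T$, different from the wellfounded branch chosen there. By uniqueness it is illfounded. So all maximal branches of $\T$ are illfounded, and so is the last model if there is one.

Let $B$ be the set of maximal branches. It has countable rank, so $B$ and its subsets belong to all the models and are fixed by all the embeddings.

We claim that for every wellfounded $M_\xi$, each partial function $h$ from $B$ into $M_\xi$ is a union of countably many functions in $M_\xi$. This is trivial for $\xi=0$. If $\xi$ is a limit, divide $\dom(h)$ according to the first $\eta<_\T\xi$ with $h(e)\in\ran(i_{\eta\xi})$, use the induction hypothesis on the preimages, and apply $i_{\eta\xi}$. If $\xi=\eta+1$, write $h(e)=[a_e,f_e]$. By induction, $\dom(h)$ is a countable union of sets $D$ for which $\vec a=(a_e\mid e\in D)\in M_\eta$ and $\vec f=(f_e\mid e\in D)\in M_{\eta^*}$. Then $\vec a\in V^{M_\eta}_{\lambda_\eta}\subseteq M_\xi$, and $h\res D$ is computed from $\vec a$ and $i_{\eta^*\xi}(\vec f)$.

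For each $e\in B$, choose $\xi^e_0<\xi^e_1<\cdots$ in $e$ and ordinals $\gamma^e_n$ such that $i_{\xi_n^e\xi^e_{n+1}}(\gamma^e_n)>\gamma^e_{n+1}$ for all $n$. For each $n$ and $\xi$, write the function $e\mapsto\gamma_n^e$ on $\{e\mid\xi^e_n=\xi\}$ as $\bigcup_{k<\omega}h_{n,\xi,k}$, with $h_{n,\xi,k}\in M_\xi$. Then for all $\xi<_\T\xi'$ and all $n,k,k'$,
\begin{equation}\label{eq:desc}
i_{\xi\xi'}(h_{n,\xi,k})>h_{n+1,\xi',k'}\quad\text{at every point of their common domain.}
\end{equation}

Take a sufficiently large inaccessible $\theta$, a ctm $P$, and an elementary $\pi\colon P\to V_\theta$ whose range contains the tree order, the sequence of extenders of $\T$, and the system of functions $h_{n,\xi,k}$. We mark preimages under $\pi$ by bars. The preimages of the extenders define a putative tree $\bar\T$ on $P$ with the same tree order. By Lemma~\ref{lem:cover}(1) and elementarity, it satisfies the boundedness assumption of Theorem~\ref{thm:MS}. Its last model, if there is one, is illfounded by elementarity. So there are $e\in B$ and an elementary $\sigma\colon\bar M_e\to V_\theta$ with $\sigma\circ\bar\imath_{0e}=\pi$.

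For each $n$, choose $k$ such that the domain $D_n$ of $h_n=h_{n,\xi^e_n,k}$ contains $e$, and put
\[
g_n=\sigma\bigl(\bar\imath_{\xi^e_ne}(\bar h_n)\bigr).
\]
The embeddings of $\bar\T$ fix $\bar D_n$, so $g_n$ is an ordinal-valued function with domain $\sigma(\bar\imath_{0e}(\bar D_n))=D_n$. By~\eqref{eq:desc} and elementarity, $g_n>g_{n+1}$ on $D_n\cap D_{n+1}$. Hence $g_0(e)>g_1(e)>\cdots$, a contradiction. This proves Theorem~\ref{thm:branch}.
\end{proof}

To sum up this section: countable iteration trees on $V$ can always be continued, and there is never a choice to make at a limit stage.

\section{The \texorpdfstring{$\Omega$}{Omega} Conjecture}\label{sec:omega}

In this section we turn Theorem~\ref{thm:branch} into a universally Baire iteration strategy, and show that this strategy serves as a proof in $\Omega$-logic.

A tree is \emph{above $\kappa$} if all its critical points are at least $\kappa$. A \emph{$(\chi+1)$-strategy for $P$ above $\kappa$} is a function which chooses a cofinal wellfounded branch of every tree on $P$ above $\kappa$, of limit length at most $\chi$, that follows its earlier choices. We also require that all the ultrapowers arising in such trees be wellfounded.

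The next lemma is a form of Woodin's genericity iteration (see \cite{Farah,SteelOut}). We include the proof to check that it produces a tree of our kind.

\begin{Lem}\label{lem:gen}
Let $P$ be a ctm in which $\bar\delta$ is Woodin and $\bar F\in V_{\bar\delta}$ is a nice extender with critical point $\bar\kappa$. Let $\alpha\ge\omega$ and $\chi=|V_\alpha|^+$. Suppose there is a $(\chi+1)$-strategy for $P$ above $\bar\kappa$. Then there are a transitive $Q$, an elementary $i\colon P\to Q$ with $i(\bar\kappa)>\alpha$, and a set generic extension $Q[X]$ of $Q$ such that $V_\alpha^{Q[X]}=V_\alpha$.
\end{Lem}

\begin{proof}
Let $\gamma=|V_\alpha|$, and let $X\subseteq\gamma$ code the structure $(V_\alpha,\in)$. We build a tree $\T$ on $P$, following the strategy at limit stages.

For $\xi\le\gamma$, let $E_\xi=i_{0\xi}(\bar F)$. Each critical point exceeds all earlier lengths, so this part of the tree is linear. Put $\nu=\lambda_\gamma$. Then $\gamma<\nu<i_{0,\gamma+1}(\bar\kappa)$.

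For $\xi>\gamma$, consider the nice extenders of $M_\xi$ which have rank below $i_{0\xi}(\bar\delta)$, have critical point above $\nu$, and are violated by $X$. If there are none, stop. Otherwise let $\lambda_\xi$ be the least length of such an extender. Among those of that length, choose $E_\xi$ to minimize $i_{E_\xi}(\lambda_\xi)$, as computed in $M_\xi$. Note that $\xi^*>\gamma$.

We check that the lengths increase. A candidate of length less than $\lambda_\xi$ in a later model would already be a candidate in $M_\xi$, by (T1). So the lengths never decrease, and it is enough to rule out a candidate $E$ of length $\lambda_\xi$ in $M_{\xi+1}$. Such an $E$ would belong to $U=\Ult(M_\xi,E_\xi)$, and would be a candidate in $M_\xi$. Since $i_E(\lambda_\xi)$ is computed from $(V_{\lambda_\xi}^{M_\xi},\in,E)\in U$, we would have
\[
i_E(\lambda_\xi)<(\lambda_\xi^+)^U<i_{E_\xi}(\lambda_\xi),
\]
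contrary to the choice of $E_\xi$.

Suppose the construction does not stop before stage $\chi$. All models before $M_\chi$ have size at most $\gamma$. Take a transitive $H$ of size $\gamma$ and an elementary $\sigma\colon H\to H_{\chi^+}$, with $\T$ and $X$ in its range and with critical point $\xi>\gamma$, so that $\sigma(\xi)=\chi$. The branch leading to $\chi$ is closed, so $\xi<_\T\chi$. The map $\sigma$ fixes the models before $M_\xi$ pointwise, and $M_\xi$ is their direct limit along this branch. Hence $M_\xi\in H$ and $\sigma\res M_\xi=i_{\xi\chi}$.

Let $\eta+1$ be the successor of $\xi$ on this branch. Choose $\Phi\in\dom(E_\eta)\subseteq M_\xi$ and $\psi\in E_\eta(\Phi)$ witnessing that $X$ violates $E_\eta$. Then $\psi\in i_{\xi,\eta+1}(\Phi)$, and $i_{\eta+1,\chi}$ fixes $\psi$ by (T2). So $X$ satisfies a member of $i_{\xi\chi}(\Phi)=\sigma(\Phi)$. Since $\sigma(X)=X$, it satisfies a member of $\Phi$. This is a contradiction.

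So the construction stops at some model $Q$. Let $i\colon P\to Q$ be the iteration embedding. By Theorem~\ref{thm:EA}, $X$ belongs to a generic extension $Q[X]$ of $Q$. This is a transitive model of \ZFC, so it contains the set $V_\alpha$ coded by $X$. Hence $V_\alpha^{Q[X]}=V_\alpha$.
\end{proof}

A \emph{local statement} about a real $r$ is one of the form ``there is $\alpha>\omega$ such that $V_\alpha\vDash\psi[r]$''. Up to equivalence in \ZFC, these are the $\Sigma_2$ statements about $r$. The central result of the paper is the following.

\begin{Thm}\label{thm:main}
Suppose there is a proper class of Woodin cardinals, and let $r$ be a real. There is a universally Baire set $A$ such that every $A$-closed ctm contains $r$, and the following are equivalent for every local statement $\Psi$ about $r$:
\begin{enumerate}[(1)]
\item $\Psi$ holds in some set generic extension of $V$;
\item for every universally Baire set $B$, there is a $B$-closed ctm which contains $r$ and satisfies $\Psi$;
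\item some $A$-closed ctm satisfies ``$\Psi$ holds in some set generic extension''.
\end{enumerate}
\end{Thm}

\begin{proof}
There are only set many sets of reals, so we can fix a Woodin cardinal $\delta_1$ such that every ${<}\delta_1$-universally Baire set is universally Baire. Fix Woodin cardinals $\Theta>\delta>\delta_1$ and a nice extender $F\in V_\delta$ with critical point $\kappa>\delta_1$. Let $P$ be a ctm and $\pi\colon P\to V_\Theta$ an elementary embedding with $r,F,\delta$ in its range. Let $\bar F,\bar\kappa,\bar\delta$ be the preimages of $F,\kappa,\delta$, and let $z\subseteq\omega$ code $P$. Throughout, $V_\Theta$ means the set in the ground model.

Call a putative tree $\T$ on $P$ \emph{good} if it is above $\bar\kappa$ and all models of $\pi\T$ are wellfounded. In that case the models of $\T$ are wellfounded as well. Goodness is absolute between transitive models of \ZFC{} which contain $\T$, $\pi$ and $V_\Theta$.

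\begin{Claim}\label{cl:good}
Let $G$ be generic for a poset of size less than $\kappa$. In $V[G]$, let $\T$ be a countable good tree. If $\T$ has limit length, then there is exactly one cofinal branch $e$ such that $\T^\frown e$ is good. Otherwise, every putative tree above $\bar\kappa$ which extends $\T$ by one extender is good.
\end{Claim}

\begin{proof}[Proof of Claim~\ref{cl:good}]
We may assume that the poset lies in $V_\kappa$. The tree $\pi\T$ is above $\kappa$. By the L\'evy--Solovay argument, its extenders lift to nice extenders, and its embeddings lift to the models $M_\xi[G]$. This gives an iteration tree on $V_\Theta[G]$ with the same tree order. Corresponding ultrapowers and direct limits of the two trees have the same ordinals.

Now $V_\Theta[G]$ satisfies \ZFC, has a proper class of inaccessible cardinals, and is closed under countable sequences in $V[G]$. So the lifted tree is a countable tree on the universe of $V_\Theta[G]$, which contains all its branches and judges their wellfoundedness correctly. Apply Theorem~\ref{thm:branch} in $V_\Theta[G]$.
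\end{proof}

In $V$ or any generic extension, let $S$ consist of the members of $z$ and of the pairs $(\T,\xi)$ such that $\T$ is a countable tree of limit length and $\xi$ lies on a cofinal branch $e$ for which $\T^\frown e$ is good. Fix a standard coding of hereditarily countable sets by reals. Let $\varphi(x,a)$ say that $x$ codes a member of $S$, where $a=(z,\bar\kappa,\pi,V_\Theta)$. Put $A=\{x\mid\varphi(x,a)\}$.

\begin{Claim}\label{cl:uB}
The set $A$ is universally Baire. If $G$ is generic for a countable poset, then $A_G$ is the set of codes of members of $S^{V[G]}$.
\end{Claim}

\begin{proof}[Proof of Claim~\ref{cl:uB}]
By the choice of $\delta_1$, it suffices to verify the hypotheses of Theorem~\ref{thm:TPL} at $\delta_1$. Hypothesis (1) follows from Claim~\ref{cl:good}: the good branch of a tree in $V[G]$ remains good in $V[G][H]$, and is the only good branch there.

For (2), let $j\colon V\to M\subseteq V[G]$ be given by $\mathbb Q_{<\delta_1}$. The models $M$ and $V[G]$ have the same hereditarily countable sets, $j$ fixes $P$, $z$ and $\bar\kappa$, and $j(\pi)=j\circ\pi$. Call a putative tree \emph{$j$-good} if it is good with $j(\pi)$ and $j(V_\Theta)$ in place of $\pi$ and $V_\Theta$. It is enough to show that the two notions agree on the countable putative trees of $V[G]$.

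A $j$-good tree is good, because $j(\pi)\T$ is a copy of $\pi\T$. Suppose that $\T$ is good but not $j$-good. Let $\eta$ be least such that $\T\res(\eta+1)$ is not $j$-good. By Claim~\ref{cl:good} in $V$ and the elementarity of $j$, the ordinal $\eta$ is a limit, and $(\T\res\eta)^\frown e$ is $j$-good for some cofinal branch $e$. Then $(\T\res\eta)^\frown e$ and $\T\res(\eta+1)$ are distinct good extensions of $\T\res\eta$. This contradicts Claim~\ref{cl:good} in $V[G]$.
\end{proof}

\begin{Claim}\label{cl:amenable}
Let $N$ be an $A$-closed ctm, and let $g$ be $V$-generic for a poset in $N$. Then $S^{V[g]}\cap V_\beta^{N[g]}\in N[g]$ for every ordinal $\beta\in N$.
\end{Claim}

\begin{proof}[Proof of Claim~\ref{cl:amenable}]
Call this set $Y$. Let $h$ be $V[g]$-generic for $\mathrm{Col}(\omega,\lambda)$, where $\lambda\in N$ is so large that $V_\beta^{N[g]}$ is countable in $N[g][h]$. Then $g\times h$ is $V$-generic for a poset in $N$, so $A_{g\times h}\cap N[g][h]\in N[g][h]$. By Claim~\ref{cl:good}, $Y=S^{V[g][h]}\cap V_\beta^{N[g]}$. By Claim~\ref{cl:uB}, $Y$ therefore consists of the elements of $V_\beta^{N[g]}$ which have a code in $A_{g\times h}\cap N[g][h]$. Hence $Y\in N[g][h]$.

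Choose a name $\tau\in N[g]$ for $Y$. Since $Y\in V[g]$, some $q\in h$ forces $\tau=\check Y$ over $V[g]$. Forcing for atomic formulas is absolute, so
\[
Y=\{y\in V_\beta^{N[g]}\mid q\Vdash\check y\in\tau\}\in N[g].\qedhere
\]
\end{proof}

Taking $g$ trivial, we see that every $A$-closed ctm contains $z$. So it contains $P$ and $r$, and regards $P$ as countable. We now prove the equivalence.

\begin{description}
\item[(1)$\Rightarrow$(2)]
This is Woodin's soundness argument. Let $\mathbb P$ force that $\alpha$ witnesses $\Psi$, and let $\theta$ be inaccessible with $\mathbb P,\alpha\in V_\theta$. Let $U_0,U_1$ witness that $B$ is ${<}\theta$-universally Baire. Take a ctm $H$ and an elementary embedding of $H$ into a larger $V_{\theta'}$, with $r$ and all these objects in its range. Mark preimages by bars. Choose in $V$ an $H$-generic filter $g\subseteq\bar{\mathbb P}$, and put $N=V_{\bar\theta}^{H[g]}$. Then $N$ is a ctm which contains $r$ and satisfies $\Psi$.

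Let $G$ be $V$-generic for a poset in $N$. The trees $\bar U_0$ and $\bar U_1$ project to complements in $H[g][G]$, and $p[\bar U_k]\subseteq p[U_k]$ for $k=0,1$. So $B_G\cap N[G]$ is the projection of $\bar U_0$ in $H[g][G]$, and this set belongs to $N[G]$. Thus $N$ is $B$-closed.

\item[(2)$\Rightarrow$(3)]
Take $B=A$.

\item[(3)$\Rightarrow$(1)]
Let $N$ be as in (3). Let $g$ be $V$-generic for a poset in $N$ which forces $\Psi$ over $N$, and let $\alpha$ witness $\Psi$ in $N[g]$. Put $\chi=(|V_\alpha|^+)^{N[g]}$.

Every tree in $N[g]$ is countable in $V[g]$, so Claim~\ref{cl:good} applies to it. The trees on $P$ in $N[g]$ of length at most $\chi$ form a set in $N[g]$. By Claim~\ref{cl:amenable}, the function which assigns to each good one of limit length its good branch belongs to $N[g]$. By Claim~\ref{cl:good} and induction, every tree above $\bar\kappa$ which follows this function is good. So in $N[g]$ this function is a $(\chi+1)$-strategy for $P$ above $\bar\kappa$.

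Apply Lemma~\ref{lem:gen} inside $N[g]$. We obtain an elementary $i\colon P\to Q$ and a generic extension $Q[X]$ with $V_\alpha^{Q[X]}=V_\alpha^{N[g]}$. Hence $Q[X]\vDash\Psi$, and $Q$ satisfies that $\Psi$ can be forced. Since $i$ and $\pi$ are elementary and fix $r$, the same is true in $P$, and then in $V_\Theta$. A poset which forces a local statement over $V_\Theta$ forces it over $V$.
\end{description}
This proves Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $r$ code $T$, and let $A$ be given by Theorem~\ref{thm:main}. The assertion that some $V_\alpha$ satisfies $T\cup\{\neg\phi\}$ is equivalent to a local statement $\Psi$ about $r$, and $T\vDash_\Omega\phi$ says that $\Psi$ cannot be forced. If $T\vDash_\Omega\phi$, then (3) of Theorem~\ref{thm:main} fails, so $A$ witnesses $T\vdash_\Omega\phi$. If $T\nvDash_\Omega\phi$, then (2) holds, so no universally Baire set witnesses $T\vdash_\Omega\phi$.
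\end{proof}

One might hope to avoid the choice of $\delta_1$ by extending Theorem~\ref{thm:branch} to trees of every length. This is impossible, even with the help of any large cardinal axiom that is preserved by set forcing.

\begin{Prop}\label{prop:sharp}
Suppose there is a proper class of Woodin cardinals. Then in some set generic extension there is an iteration tree on the universe which cannot be continued. That is, either it has limit length and no cofinal wellfounded branch, or some extension of it by one extender has an illfounded last model.
\end{Prop}

\begin{proof}
Let $\kappa$ be the least ordinal which is the critical point of a nice extender in some set generic extension. Work in such an extension, and let $F$ be such an extender. Let $\alpha$ be the length of $F$ plus $\omega$, and take Woodin cardinals $\Theta>\delta>\alpha$. Let $P$ be a ctm and $\pi\colon P\to V_\Theta$ elementary, with $F$ and $\delta$ in its range and $\pi(\bar\kappa)=\kappa$.

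Suppose that every tree on the universe can be continued. By copying and the Axiom of Choice, $P$ has a $(|V_\alpha|^++1)$-strategy above $\bar\kappa$. Take $i\colon P\to Q$ and $Q[X]$ from Lemma~\ref{lem:gen}. In $Q[X]$, the set $F$ is a nice extender whose critical point is less than $i(\bar\kappa)$. By elementarity, some forcing over $V_\Theta$ adds a nice extender with critical point less than $\kappa$. It does so over the whole universe too, contrary to the minimality of $\kappa$.
\end{proof}

To sum up this section: for each real $r$, a single universally Baire set determines which $\Sigma_2$ statements about $r$ can be forced.

\section{Completeness, validity and L\"owenheim numbers}\label{sec:sol}

In this section we return to second-order logic. We first describe the universally Baire proofs in terms of Henkin models.

\begin{Def}
Let $T$ be a second-order theory and $\phi$ a second-order sentence.
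\begin{enumerate}[(1)]
\item $T\vDash^{2b}\phi$ if $T\cup\{\neg\phi\}$ has no Boolean-valued model.
\item For a universally Baire set $A$, an \emph{$A$-Henkin structure} is given by an $A$-closed ctm $N$ and a first-order structure in $N$. Its second-order variables range over the relations which belong to $N$.
\item $T\vdash^{2b}\phi$ if there are a countable $T_0\subseteq T$ and a universally Baire set $A$ such that $\phi$ holds in every $A$-Henkin model of $T_0$. Here we identify the vocabulary of $T_0\cup\{\phi\}$ with a set of natural numbers.
\end{enumerate}
\end{Def}

\begin{Thm}\label{thm:complete}
Suppose there is a proper class of Woodin cardinals. For every second-order theory $T$, of any size, and every second-order sentence $\phi$, we have $T\vDash^{2b}\phi$ if and only if $T\vdash^{2b}\phi$.
\end{Thm}

\begin{proof}
By Theorem~\ref{thm:IV}(2), $T\vDash^{2b}\phi$ if and only if $T_0\vDash^{2b}\phi$ for some countable $T_0\subseteq T$. Fix a countable $T_0$, and let $r$ code $T_0\cup\{\neg\phi\}$. The assertion that this theory has a full model is equivalent to a local statement $\Psi$ about $r$. By Theorem~\ref{thm:IV}(1), $T_0\vDash^{2b}\phi$ if and only if $\Psi$ cannot be forced.

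If $\Psi$ cannot be forced, take $A$ from Theorem~\ref{thm:main}. Every $A$-closed ctm contains $r$ and satisfies $\neg\Psi$, so $T_0\cup\{\neg\phi\}$ has no $A$-Henkin model. If $\Psi$ can be forced, then Theorem~\ref{thm:main}(2) provides a $B$-Henkin model of $T_0\cup\{\neg\phi\}$ for every universally Baire set $B$.
\end{proof}

\begin{Cor}\label{cor:validity}
Suppose there is a proper class of Woodin cardinals, and let $\delta_0$ be the least one. Then $0^{2b}$ is definable without parameters over $(H_{\delta_0^+},\in)$. In particular it is $\Delta_2$-definable, and $0^{2b}<_{\mathrm T}0^2$.
\end{Cor}

\begin{proof}
Woodin proved that if there is a proper class of Woodin cardinals and the $\Omega$ Conjecture holds, then $0^\Omega$ is definable without parameters over $(H_{\delta_0^+},\in)$; see~\cite{WGM}. By the Main Theorem and Theorem~\ref{thm:IV}(2), so is $0^{2b}$. The theory of this structure is $\Delta_2$-definable, and hence so is every set computable from $0^{2b}$. Since $0^2$ is $\Pi_2$-complete~\cite{Vaa}, it computes $0^{2b}$ but is not computable from it.
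\end{proof}

Recall that the L\"owenheim number of a logic is the least infinite $\kappa$ such that every satisfiable sentence has a model whose first-order universe has size at most $\kappa$.

\begin{Cor}\label{cor:low}
If there is a proper class of Woodin cardinals, then $\ell^{2b}<\ell^2$.
\end{Cor}

\begin{proof}
Consider the ordinals $\alpha=\beth_\alpha>\delta_0$ for which there is an infinite $\beta<\alpha$ such that every sentence $\phi$ with $\neg\phi\notin0^{2b}$ has a Boolean-valued model in $V_\beta$. Such ordinals exist by Replacement, and each of them satisfies $\ell^{2b}\le|V_\beta|<\alpha$.

If $\alpha=\beth_\alpha>\delta_0$, then $V_\alpha$ computes $\delta_0$ and Boolean values correctly, and by Corollary~\ref{cor:validity} it computes $0^{2b}$ correctly. So the property of $\alpha$ above is first-order over $V_\alpha$. The structures $(V_\alpha,\in)$ are characterized in full second-order logic (see \cite[Section~2]{Ikegami}). Hence there is a second-order sentence whose full models are, up to isomorphism, exactly the $V_\alpha$ with this property. It has a model, and all its models have size greater than $\ell^{2b}$.
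\end{proof}

\begin{Rem}
In Corollary~\ref{cor:low} one cannot replace $\ell^2$ by $\delta_0$, although $\ell^{2b}<\delta_0$ is consistent~\cite{IV}. Let $\delta$ be the least ordinal which is a Woodin cardinal in some set generic extension, and pass to such an extension. There $\delta=\delta_0$. Consider the sentence which describes the structures $V_\alpha$ with $\alpha$ a limit ordinal above a Woodin cardinal. By Theorem~\ref{thm:IV}(1) and the minimality of $\delta$, all its Boolean-valued models have size greater than $\delta$. So $\ell^{2b}>\delta_0$ in that extension.
\end{Rem}

\section{Questions}\label{sec:Q}

We end with two questions which our methods do not answer.

\begin{Q}
Does a proper class of Woodin cardinals imply that $0^{2b}$ is definable in third-order arithmetic?
\end{Q}

By the Main Theorem and the results of Woodin recalled in \cite[Section~1]{Ikegami}, the $\mathsf{AD}^+$ Conjecture would give a positive answer.

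\begin{Q}
Suppose that for every set $a$, the $\Sigma_2$ statements about $a$ which can be forced are the same in all set generic extensions. Does the conclusion of Theorem~\ref{thm:main} follow, without assuming that there are Woodin cardinals in $V$?
\end{Q}

\end{document}
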